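\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\Kb}{\overline{K}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\dist}{dist}

\title{Twins, theta constants, and CM hyperelliptic Jacobians with ordinary reduction at $2$}
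\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a hyperelliptic curve $Y$ over $\overline{\qq}$ whose Jacobian has complex multiplication, we show that if the Jacobian has ordinary reduction at some place above $2$, then the genus of $Y$ is at most $5$. We make no assumption on the endomorphism order, on the simplicity of the Jacobian, or on the reduction of the curve itself. It was known that each genus $g \geq 8$ contains only finitely many hyperelliptic curves with complex multiplication, but that result does not say which isogeny classes occur. Ours excludes entire isogeny classes in every dimension $g \geq 6$, among them all those with complex multiplication by an algebra in which $2$ splits completely. The proof pairs the branch points of $Y$ into twins and compares the $2$-adic distances between the twins with the action of inertia on theta constants.
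\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper concerns hyperelliptic curves whose Jacobians have complex multiplication, and the way in which those Jacobians reduce at the prime $2$. Let $Y$ be a smooth projective curve of genus $g \geq 2$ in characteristic $0$ with an affine equation
\[ y^2 = f(x) = \prod_{p \in \BB} (x - p), \qquad |\BB| = 2g + 2, \]
and let $J$ be its Jacobian. We say that $J$ has \emph{complex multiplication} (CM) by $E$ if $E$ is a product of CM fields, of total degree $2g$, which is a subalgebra of the geometric endomorphism algebra of $J$. In that case $Y$ can be defined over $\overline{\qq}$, and $J$ has good reduction at every finite place of $\overline{\qq}$, although $Y$ need not.

\subsection{The main problem}

Coleman \cite{Col} conjectured that a fixed large genus contains only finitely many curves with CM Jacobian. For hyperelliptic curves this is a theorem of Chen, Lu, and Zuo, which relies on Tsimerman's proof \cite{Tsi} of the Andr\'e--Oort conjecture.

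\begin{thm}[{\cite[Theorem 1.1]{CLZ}}] \label{thm CLZ}
For each $g \geq 8$, only finitely many complex hyperelliptic curves of genus $g$ have CM Jacobian.
\end{thm}

These finite sets are never empty, since they contain the curve $y^2 = x^{2g+1} + 1$, and the theorem does not tell us what else they contain. This leaves the problem of deciding which CM abelian varieties are isogenous to hyperelliptic Jacobians. One difficulty is that a single isogeny class contains infinitely many principally polarized varieties, with endomorphism orders of unbounded conductor. We solve the problem in all dimensions $g \geq 6$ for the varieties which are ordinary at some place above $2$.

\subsection{A summary of the results}

\begin{thm} \label{thm main}
Let $Y / \overline{\qq}$ be a hyperelliptic curve of genus $g$ whose Jacobian $J$ has CM, and suppose that $J$ has ordinary reduction at some place above $2$.
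\begin{enumerate}[(a)]
\item We have $g \leq 5$.
\item If the Serre--Tate parameters of $J$ at this place all equal $\pm 1$ (for instance, if $J$ is the canonical lift of its reduction), then we have $g \leq 3$.
\end{enumerate}
\end{thm}

The hypotheses of part (a) depend only on the isogeny class of $J$, and they can be read off from a CM type. The simplest instance is the following.

\begin{cor} \label{cor split}
Let $E$ be a product of CM fields, of total degree at least $12$, in each of which $2$ splits completely. Then no hyperelliptic Jacobian has CM by $E$.
\end{cor}

\begin{proof}
View the CM type $\Phi$ as a set of homomorphisms $E \to \overline{\qq}_2$, and let $H_w$ be the set of all homomorphisms inducing a given place $w$ of $E$. By the Shimura--Taniyama formula \cite{Tate}, the slopes of the reduction are the numbers $|\Phi \cap H_w| / |H_w|$. Here $|H_w| = 1$, so the reduction is ordinary and Theorem \ref{thm main} applies.
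\end{proof}

Infinitely many curves of genus $2$ satisfy the hypotheses of Theorem \ref{thm main}. We do not determine which of the genera $3$, $4$, $5$ occur.

\subsection{Comparison to earlier work}

A recent preprint of J.~Chen \cite{Chen} gives the finiteness statement for all curves of genus $g \geq 1000$, and Chai and Oort \cite{CO} deduced it from the Andr\'e--Oort conjecture for Jacobians of dimension $g \geq 4$ with CM by a Weyl field. Like Theorem \ref{thm CLZ}, these are finiteness results in one genus at a time. Under its hypothesis at $2$, Theorem \ref{thm main} replaces finiteness by non-existence, and it also covers the genera $6$ and $7$.

The idea of using canonical lifts to obstruct Jacobians goes back to Dwork and Ogus \cite{DO}, who treated sufficiently general ordinary curves, and to Oort and Sekiguchi \cite{OS}, who treated certain curves with automorphisms. De Jong and Noot \cite{dJN} studied \emph{quasi-canonical} lifts, whose Serre--Tate parameters are roots of unity, in connection with Coleman's conjecture. To exclude a whole isogeny class, we have to handle quasi-canonical lifts of every order, and every special fiber, including the reducible ones. To our knowledge, no bound on the genus in the situation of Theorem \ref{thm main}(a) was known.

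We use ideas from several sources. Dokchitser and Morgan \cite{DM} described ordinary reduction at $2$ in terms of branch points lying close together in pairs, and Proposition \ref{prop twins} is a version of this which only assumes good reduction of the Jacobian. To study the reduction of $Y$ we measure how closely $f$ can be approximated by a square on a given disc, factor by factor, as Fiore and Yelton do with their part-square decompositions \cite{FY}. Finally, the device of choosing a Galois element that moves a torsion point by a point of small order is due to Boxall \cite{Box}.

\subsection{Outline of the paper}

In \S\ref{sec theta} we describe the action of inertia on the theta constants of $J$; it is governed by the order $2^n$ of the Serre--Tate parameters. In \S\ref{sec twins} we divide the branch points into $g + 1$ twins and express certain theta constants through their cross-ratios. In \S\ref{sec small} we treat small values of $n$ and prove Theorem \ref{thm main}(b). When $n \geq 2$, a particular element of inertia gives exact relations among the cross-ratios, which we expand $2$-adically in \S\ref{sec conjugating}. In \S\ref{sec counting} we show that these relations allow at most six twins, which proves Theorem \ref{thm main}(a). We end with some examples in \S\ref{sec examples}.

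\subsection{Notation and conventions}

We keep the hypotheses of Theorem \ref{thm main} until the end of \S\ref{sec counting}, and we use the following notation.
\begin{itemize}
\item $\ff$ is an algebraic closure of $\ff_2$, $W$ is its ring of Witt vectors, $K_0 = W[1/2]$, and $\Kb$ is an algebraic closure of $K_0$.
\item $v$ is the valuation of $\Kb$ with $v(2) = 1$; its valuation ring is $\OO$, with maximal ideal $\mm$. We write $a \approx b$ to mean $a / b \in 1 + \mm$.
\item $K_m = K_0(\mu_{2^m})$ and $K_\infty = \bigcup_m K_m$. The cyclotomic character $\chi : \Gal(\Kb / K_0) \to \zz_2^\times$ is surjective.
\item $\log$ and $\exp$ are the $2$-adic functions. They give inverse isometries between $1 + 4\OO$ and $4\OO$.
\item $N = g + 1$, and an \emph{index} is an element of $\{1, \dots, N\}$. For a set $S$ of indices, $t^S = \prod_{i \in S} t_i$.
\end{itemize}
We fix an embedding $\overline{\qq} \hookrightarrow \Kb$ inducing the given place, as well as a field isomorphism $\Kb \cong \cc$. The reduction of $J$ is denoted $\bar{J} / \ff$.

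\section{Theta constants of quasi-canonical lifts} \label{sec theta}

In this section we do not use the fact that $J$ is a Jacobian. We single out certain quotients of theta constants, bound their valuations, and compute their Galois conjugates.

\subsection{Frames and theta constants}

Writing $\mathbf{e}(z) = e^{\pi \sqrt{-1} z}$, for $a, b \in \{0, 1\}^g$ we set
\[ \theta[a, b](z, \tau) = \sum_{m \in \zz^g + a/2} \mathbf{e}(m^t \tau m + 2 m^t z + m^t b), \qquad z_a(\tau) = \theta[a, 0](0, 4\tau) = \sum_{m \equiv a \ (2)} \mathbf{e}(m^t \tau m). \]
If $c$ is a symmetric integer matrix and $\gamma$ is diagonal with entries $\pm 1$, the series show that
\begin{equation} \label{eq z}
\theta[0, b](0, \tau) = \sum_a (-1)^{a^t b} z_a(\tau), \qquad z_a(\tau + \tfrac{1}{2} c) = \sqrt{-1}^{\, a^t c a} z_a(\tau), \qquad z_a(\gamma \tau \gamma) = z_a(\tau).
\end{equation}

A \emph{frame} of a principally polarized abelian variety $X / \cc$ is a symplectic basis $(\mathbf{x}, \mathbf{y})$ of $T_2 X$, normalized so that the vectors $\mathbf{x}_r = e_r$, $\mathbf{y}_r = \tau e_r$ form a frame of $\cc^g / (\zz^g + \tau \zz^g)$. A Siegel modular function $\varphi$ of $2$-power level can be evaluated at a framed variety, by using any $\tau$ which gives the frame modulo a high power of $2$. If $\varphi$ is a quotient of forms with rational Fourier coefficients, such as the even theta constants and the $z_a$, then for $\sigma \in \Gal(\Kb / K_0)$ we have
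\begin{equation} \label{eq reciprocity}
\sigma \big( \varphi(X, \mathbf{x}, \mathbf{y}) \big) = \varphi(X^\sigma, \chi(\sigma)^{-1} \sigma \mathbf{x}, \sigma \mathbf{y}).
\end{equation}
Indeed, by the $q$-expansion principle, $\varphi$ is defined over $\qq$ on the moduli space with level structure $\mu_{2^m}^g \times (\zz / 2^m)^g$ for large $m$; see \cite[Chapter V]{FC} or \cite[\S 26]{Shi}.

The next congruence is familiar from Mestre's $2$-adic arithmetic-geometric mean \cite{Mes}. We include a proof in the generality that we need.

\begin{lemma} \label{lemma integrality}
Suppose that $X = \cc^g / (\zz^g + \tau \zz^g)$ has good ordinary reduction and that the kernel of reduction on $X[2]$ is $\frac{1}{2} \zz^g / \zz^g$. Then $\theta[0, 0](0, \tau) \neq 0$, and $\theta[a, 0](0, \tau) / \theta[0, 0](0, \tau) \in 2\OO$ for $a \neq 0$.
\end{lemma}

\begin{proof}
Extend $X$ to an abelian scheme $\mathcal{X}$ over a large finite extension of $W$, and let $\mathcal{L}$ be the pullback of the Poincar\'e bundle along the graph of the polarization. The even functions $\Theta_a(z) = \theta[a, 0](2z, 2\tau)$ form a basis of $H^0(X, \mathcal{L})$. The preimage of $\mathcal{X}[2]^0 \cong \mu_2^g$ in the theta group of $\mathcal{L}$ is diagonalizable, and its weight spaces are the lines $\cc \Theta_a$. Hence $H^0(\mathcal{X}, \mathcal{L})$ has a basis consisting of multiples $s_a$ of the $\Theta_a$. Translation by $\frac{1}{2} \tau (a - a')$ inverts $\Theta_a / \Theta_{a'}$, and it inverts $s_a / s_{a'}$ up to a unit, so these two functions differ by a unit factor.

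Since $\mathcal{L}$ is globally generated, there is an $a_0$ such that all $F_a = \Theta_a / \Theta_{a_0}$ are regular along the zero section. They restrict to integral power series on the formal group $\widehat{\mathbb{G}}_m^g$, whose multiplicative coordinates we call $t_1, \dots, t_g$. For $a \neq a_0$, the function $F_a$ transforms under a nontrivial character of $\mu_2^g$, so it is odd in some $t_r$. This gives $t_r \partial F_a / \partial t_r \equiv F_a \pmod 2$. The left side vanishes at the origin because $F_a$ is invariant under inversion, and so $\Theta_a(0) \in 2 \Theta_{a_0}(0) \OO$.

Now use the duplication formula $\theta[a, 0](0, \tau)^2 = \sum_{a'} \Theta_{a'}(0) \Theta_{a + a'}(0)$. For $a = 0$ the sum is a unit times $\Theta_{a_0}(0)^2$. For $a \neq 0$ its terms are equal in pairs, so it lies in $4 \Theta_{a_0}(0)^2 \OO$.
\end{proof}

\subsection{The action of inertia}

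Since $J$ has CM, the Galois module $V_2 J$ over a finite extension of $K_0$ is semisimple, and its connected-\'etale sequence splits. The class of that sequence is the Kummer class of the Serre--Tate parameters, which are therefore roots of unity (cf.\ \cite{dJN}). We let $2^n$ be the order of the group that they generate.

Let $A / W$ be the canonical lift of $\bar{J}$ with its principal polarization. It has a frame $(\mathbf{x}, \mathbf{y}^0)$ such that $\sigma \mathbf{x} = \chi(\sigma) \mathbf{x}$ and $\sigma \mathbf{y}^0 = \mathbf{y}^0$ for all $\sigma \in \Gal(\Kb / K_0)$. For a symmetric matrix $\beta$ over $\qq_2$, let $A_\beta$ be the variety isogenous to $A$ with frame $(\mathbf{x}, \mathbf{y}^0 + \beta \mathbf{x})$.

By \cite[Theorem 2.1]{Katz}, multiplication by $2^m$ on $\bar{J}$ lifts to an isogeny $J \to A$ if and only if $m \geq n$. The resulting quasi-isogeny lifting the identity respects the polarizations, and it identifies both the connected and the \'etale parts of the two Tate modules. It follows that $J = A_\beta$ for some $\beta$, and that $n \geq 0$ is the least integer for which $2^n \beta$ is integral.

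\begin{prop} \label{prop Z}
Write $Z_a(\beta)$ for the value of $z_a / z_0$ at $A_\beta$.
\begin{enumerate}[(a)]
\item This value is defined, and it lies in $2\OO$ if $a \neq 0$.
\item We have $Z_a(\beta + \frac{1}{2} c) = \sqrt{-1}^{\, a^t c a} Z_a(\beta)$ for every symmetric matrix $c$ over $\zz_2$.
\item We have $\sigma Z_a(\beta) = Z_a(\chi(\sigma) \beta)$. Every quotient of nonzero theta constants of $A_\beta$ lies in $K_\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $\tau$ gives the frame $(\mathbf{x}, \mathbf{y})$ of $A_\beta$ to high precision. Then $4\tau$ corresponds to the quotient of $A_\beta$ by the connected part of its $4$-torsion, with frame $(\frac{1}{4} \mathbf{x}, \mathbf{y})$, and Lemma \ref{lemma integrality} gives (a). Approximating $c$ by an integer matrix, we see that $\tau + \frac{1}{2} c$ corresponds to $A_{\beta + c/2}$, so (b) follows from (\ref{eq z}). Finally, (\ref{eq reciprocity}) says that $\sigma$ sends the value of $\varphi$ at $A_\beta$ to its value at $A_{\chi(\sigma) \beta}$, which proves (c).
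\end{proof}

From now on $\beta$ is the matrix with $J = A_\beta$, and $\mathbf{y} = \mathbf{y}^0 + \beta \mathbf{x}$.

\section{Twins and tubes} \label{sec twins}

We now bring in the branch points. We recall the following from \cite[Chapter IIIa]{Mum}. The group $J[2]$ consists of the even subsets of $\BB$ modulo complements, and the Weil pairing is the parity of the intersection. The theta functions $\theta_T$ with characteristics are indexed by the subsets $T \subseteq \BB$ with $|T| \equiv N \pmod 2$, modulo complements, and $J[2]$ acts on them by symmetric difference. We have $\theta_T(0) \neq 0$ if and only if $|T| = N$. In that case, for $p \in T$, the divisor of $Q \mapsto \theta_T(Q - p)$ on $Y$ is the sum of the points of $T \smallsetminus \{p\}$.

\subsection{Pairing off the branch points}

Let $G \subset J[2]$ be the kernel of reduction, which is spanned by the images of the $\mathbf{x}_r$.

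\begin{prop} \label{prop twins}
The set $\BB$ is a disjoint union of $N$ pairs $\{\alpha_i, \alpha_i'\}$ whose classes generate $G$. The characteristics $[0, b]$ correspond to the sets $T$ containing one point of each pair.
\end{prop}

\begin{proof}
By (\ref{eq z}) and Proposition \ref{prop Z}(a), no $\theta[0, b]$ vanishes at $0$. The subsets of $\BB$ representing elements of $G$ form a self-dual binary code $\tilde{G}$, and we have just found a coset $T + \tilde{G}$ all of whose members have size $N$. Such codes are well understood (cf.\ \cite{Elk}), and we can argue directly. Averaging the identity $\big( \sum_{p \in \BB} (-1)^{|T' \cap \{p\}|} \big)^2 = 0$ over $T' \in T + \tilde{G}$ gives
\[ 2N + 2 \sum_{\{p, q\} \in \tilde{G}} (-1)^{|T \cap \{p, q\}|} = 0. \]
The pairs in $\tilde{G}$ are disjoint because $\tilde{G}$ is isotropic. So there are exactly $N$ of them, and each meets $T$ once. They span $\tilde{G}$, which has dimension $N$.
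\end{proof}

We call these pairs \emph{twins}, and we name their elements so that $[0, 0]$ corresponds to $\{\alpha_1, \dots, \alpha_N\}$. To a class in $J[2] / G$ we attach the set of indices of the twins which it meets once. This identifies $J[2] / G = \bar{J}[2](\ff)$ with the group $M$ of even sets of indices. If $S \in M$ corresponds to $\sum a_r \mathbf{y}_r$, we write $Z_S = Z_a(\beta)$.

\begin{dfn}
The \emph{theta polynomial} of $Y$ is the multilinear polynomial $P(t) = \sum_{S \in M} Z_S t^S$. For $i \neq k$ we set
\[ \lambda_{ik} = \frac{(\alpha_i - \alpha_k)(\alpha_i' - \alpha_k')}{(\alpha_i - \alpha_k')(\alpha_i' - \alpha_k)}. \]
\end{dfn}

The constant term of $P$ is $1$ and its other coefficients lie in $2\OO$. Hence $P(s') / P(s) \in 1 + 4\OO$ for all $s, s' \in \{\pm 1\}^N$. By (\ref{eq z}) we have $P(s) = \theta_T(0) / z_0$, where $T$ contains $\alpha_i$ if $s_i = 1$ and $\alpha_i'$ if $s_i = -1$.

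\begin{prop} \label{prop cross-ratios}
\begin{enumerate}[(a)]
\item Every cross-ratio of four branch points is a square in $K_\infty$.
\item We have $\lambda_{ik} \in 1 + 16\OO$. Setting $u_{ik} = \frac{1}{16} \log \lambda_{ik} \in \OO \smallsetminus \{0\}$, for $s \in \{\pm 1\}^N$ we have
\begin{equation} \label{eq pairwise}
2 \log P(s) = \mathrm{const} + 4 \sum_{i < k} u_{ik} s_i s_k.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Let $|T| = N$, and take distinct points $p, q \in T$ and $p', q' \notin T$. Let $T^p$, $T^q$, $T^{pq}$ be obtained from $T$ by replacing $p$ with $p'$, or $q$ with $q'$, or both. Comparing divisors shows that $(\theta_{T^q} / \theta_T)^2 (Q - p)$ is a constant times $(x(Q) - q') / (x(Q) - q)$. Evaluating at $p'$ and at $p$ gives the classical formula
\[ \frac{(p - q)(p' - q')}{(p - q')(p' - q)} = \pm \bigg( \frac{\theta_T(0) \, \theta_{T^{pq}}(0)}{\theta_{T^p}(0) \, \theta_{T^q}(0)} \bigg)^2. \]
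Together with Proposition \ref{prop Z}(c), this proves (a).

When all four characteristics have the form $[0, b]$, the sign is $+$, because $\theta[0, b](z) = \theta[0, 0](z + \frac{1}{2} b)$ is $\zz^g$-periodic. Using superscripts for sign changes, we get
\[ \lambda_{ik}^{s_i s_k} = \bigg( \frac{P(s) P(s^{ik})}{P(s^i) P(s^k)} \bigg)^2 \in 1 + 8\OO. \]
The logarithm of $P$ converges in $\OO[t] / (t_1^2 - 1, \dots, t_N^2 - 1)$, so $2 \log P(s) = \sum_{S \in M} h_S s^S$ with $h_S \in 4\OO$. The last display now reads $s_i s_k \log \lambda_{ik} = 4 \sum_{S \ni i, k} h_S s^S$. Thus $h_S = 0$ for $|S| > 2$, and $\log \lambda_{ik} = 4 h_{\{i, k\}} \in 16\OO$. Finally, $\lambda_{ik} \neq 1$ since the four points are distinct.
\end{proof}

\subsection{The contact graph}

We view the Berkovich projective line as a metric tree, in which two nested discs of depths $b < b'$ are at distance $b' - b$. Since $J$ has good reduction, $Y^{\mathrm{an}}$ is also a tree, and $\bar{J}$ is the polarized product of the Jacobians of the residue curves at its points of positive genus (see \cite{BPR} for this language).

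\begin{dfn}
The \emph{axis} $L_i$ is the path from $\alpha_i$ to $\alpha_i'$, and the \emph{tube} $U_i$ consists of $L_i$ and the points at distance at most $2$ from it. By the \emph{interior} of $U_i$ we mean the part at distance less than $2$. We set $d_{ik} = v(u_{ik})$ and $d_{ii} = 0$.
\end{dfn}

Moving the twin $i$ to $\{0, \infty\}$, we see that $\dist(L_i, L_k) = v(\lambda_{ik} - 1) = 4 + d_{ik}$. So $d_{ik}$ is the distance between $U_i$ and $U_k$. Two tubes share at most one point, which lies in the interior of neither.

\begin{lemma} \label{lemma tubes}
\begin{enumerate}[(a)]
\item No point of positive genus lies above the interior of a tube.
\item The path between two ramification points of $Y^{\mathrm{an}}$ maps bijectively to the path between their images, and the latter lies in $\bigcup_i U_i$. In particular, this union is connected.
\end{enumerate}
\end{lemma}

\begin{proof}
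We approximate $f$ by a square one factor at a time, as in \cite[\S\S 3.3, 3.4, 5.1]{FY}. Consider a disc at distance $r$ from $L_i$. Moving the twin to $\{0, \infty\}$ shows that, for a suitable coordinate $X$ on this disc, the factor $(x - \alpha_i)(x - \alpha_i')$ is a square times $X$ if $r = 0$, and a square times $1 + cX$ with $v(c) = r$ if $r > 0$.

In the interior of a tube, one factor has $r < 2$ and all others have $r \geq 2$. Adjoining $\sqrt{f}$ then adjoins $\sqrt{X}$ to the residue field $\ff(X)$, so the residue curve has genus $0$. This proves (a).

At a disc outside all tubes, every factor has $r > 2$, so $\sqrt{f}$ is given by a convergent binomial series and the cover splits. On the other hand, the hyperelliptic involution fixes the unique path between two ramification points pointwise. This proves (b).
\end{proof}

\begin{dfn}
Distinct indices $i, k$ are \emph{neighbors} if $d_{ik} = 0$, and the point of $U_i \cap U_k$ is then a \emph{contact point}. This defines the \emph{contact graph} on the set of indices. The \emph{width} $\delta_j$ is the greatest distance between contact points lying on $U_j$. We call $j$ a \emph{cut index} if $\delta_j > 0$.
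\end{dfn}

\begin{rmk} \label{rmk tubes}
The following facts come directly from Lemma \ref{lemma tubes}(b) and the uniqueness of paths.
\begin{enumerate}[(a)]
\item The contact graph is connected. The point of $U_m$ nearest to another tube is a contact point, and so $d_{ik} \leq d_{im} + d_{mk} + \delta_m$.
\item If $i$ and $k$ are neighbors of $j$, then $d_{ik}$ is the distance between their contact points with $U_j$. If it is positive, the open segment between these points lies in the interior of $U_j$, and removing $j$ separates $i$ from $k$ in the contact graph.
\item If there is no cut index, then all tubes pass through one point, from which the $N$ twins lie in distinct directions.
\end{enumerate}
\end{rmk}

Thus for a cut index $j$ we may write $\{1, \dots, N\} = I_1 \sqcup \{j\} \sqcup I_2$, where $I_1$ and $I_2$ are non-empty and no element of one is a neighbor of an element of the other. Then $M = M_1 \oplus M_2$, where $M_r$ consists of the even subsets of $I_r \cup \{j\}$.

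\begin{prop} \label{prop product}
In this situation, there is a decomposition $\bar{J} = \bar{J}_1 \times \bar{J}_2$ of principally polarized abelian varieties with $\bar{J}_r[2](\ff) = M_r$.
\end{prop}

\begin{proof}
Let $H_r$ be the convex hull of the points $\alpha_i$ with $i \in I_r \cup \{j\}$. It lies in the union of the corresponding tubes, and it meets the boundary of $U_j$ only at contact points with tubes indexed by $I_r$. So $H_1 \cap H_2$ lies in the interior of $U_j$, and no point of positive genus lies above it. Let $\bar{J}_1$ be the product of the factors of $\bar{J}$ coming from points above $H_1$, and let $\bar{J}_2$ be the product of the others.

The reduction of the class $(\alpha_i) - (\alpha_k)$ is trivial in the factor attached to any point off the path from $\alpha_i$ to $\alpha_k$, since both ends then specialize to the same point of that residue curve. Hence $M_r \subseteq \bar{J}_r[2](\ff)$, and equality follows from $M = M_1 \oplus M_2$.
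\end{proof}

\subsection{Ramified twins}

Suppose that a permutation of $\BB$ preserves each twin, and that it swaps exactly the twins indexed by a set $R'$. It acts on $J[2]$ by $\mathbf{x} \mapsto \mathbf{x}$, $\mathbf{y} \mapsto \mathbf{y} + c' \mathbf{x}$ for some matrix $c'$ over $\ff_2$. It adds to a point of class $S$ the twins indexed by $S \cap R'$. Therefore, when $a, a'$ correspond to $S, S' \in M$, we have
\begin{equation} \label{eq form}
a^t c' a' \equiv |S \cap S' \cap R'| \pmod 2.
\end{equation}

The lattice $T_2 J \subset V_2 A$ is stable under $\Gal(\Kb / K_n)$, which gives a model of the polarized variety $J$ over $K_n$. As $Y$ is hyperelliptic, this is the Jacobian of a model of $Y$ over $K_n$, by the precise form of Torelli's theorem \cite{Ser}. The quotient by the hyperelliptic involution is $\pp^1$, since $K_n$ has trivial Brauer group. We take $x$ to be a coordinate over $K_n$.

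An element $\sigma \in \Gal(\Kb / K_n)$ acts on $J[2]$ by $\mathbf{y} \mapsto \mathbf{y} + (\chi(\sigma) - 1) \beta \mathbf{x}$, fixing $G$. So it preserves each twin, and all branch points are defined over $K_{n+1}$.

\begin{dfn}
Let $R$ be the set of indices $i$ such that $\alpha_i$ is not defined over $K_n$.
\end{dfn}

If $n \geq 1$, taking $\chi(\sigma) = 1 + 2^n$ shows that (\ref{eq form}) holds with $c' = 2^n \beta$ and $R' = R$. In particular, $R$ is then non-empty, by the minimality of $n$.

\section{Serre--Tate parameters of small order} \label{sec small}

Our aim in this section is to prove Theorem \ref{thm main}(b). We first rule out cut indices, and we include the case $n = 2$ for later use.

\begin{prop} \label{prop no cut}
If $n \leq 1$ and $N \geq 4$, or if $n = 2$ and $N \geq 6$, then there is no cut index.
\end{prop}

\begin{proof}
Let $j$ be a cut index, and use the notation of Proposition \ref{prop product}, with $|I_1| \geq |I_2|$. The canonical lift is a product $A_1 \times A_2$, and we may assume that its frame is compatible with this. Let $\gamma$ be the diagonal matrix of the automorphism $(1, -1)$. This automorphism carries $A_\beta$ to $A_{\gamma \beta \gamma}$, changing the frame by the signs $\gamma$. We have $\gamma \beta \gamma = \beta - 2\beta'$, where $\beta'$ consists of the two off-diagonal blocks of $\beta$.

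Suppose first that $2\beta'$ is integral. By (\ref{eq form}), this holds unless $n = 2$ and $j \in R$. Then we obtain an automorphism of the polarized variety $J$ other than $\pm 1$, acting on $J[2]$ by $\mathbf{x} \mapsto \mathbf{x}$, $\mathbf{y} \mapsto \mathbf{y} + 2\beta' \mathbf{x}$. By Torelli's theorem it induces a nontrivial automorphism of $\pp^1$ preserving each twin. The corresponding form (\ref{eq form}) vanishes on $M_1 \times M_1$. Taking $S = \{i, k\}$ and $S' = \{i, l\}$ for distinct $i, k, l \in I_1 \cup \{j\}$ shows that none of these twins is swapped. So the automorphism of $\pp^1$ has at least six fixed points, which is impossible.

Now suppose that $n = 2$ and $j \in R$; we then have $|I_1| \geq 3$. By (\ref{eq z}) we have $Z_a(\beta - 2\beta') = Z_a(\beta)$. By Proposition \ref{prop Z}(b) and (\ref{eq form}), the left side is $-Z_a(\beta)$ when $|S \cap I_1|$ and $|S \cap I_2|$ are both odd. So $Z_S = 0$ for all such $S$. Equivalently,
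\[ P(s) - P(s^{I_1}) - P(s^{I_2}) + P(s^{I_1 \cup I_2}) = 0 \qquad \text{for all } s \in \{\pm 1\}^N. \]
Set
\[ X = \exp \Big( 4 \sum_{i \in I_1} u_{ij} s_i s_j \Big), \qquad V = \exp \Big( 4 \sum_{k \in I_2} u_{kj} s_k s_j \Big), \qquad h = 4 \sum_{i \in I_1, \, k \in I_2} u_{ik} s_i s_k. \]
By (\ref{eq pairwise}), our identity becomes $\exp(h) = (X + V) / (XV + 1)$.

Let three signs indexed by $I_1$ vary, and fix the others so that $V \neq 1$. As $h$ is an affine function of these three signs, the alternating product of $\exp(h)$ over the resulting cube is $1$. The values of $X$ at the even vertices have the form $X_0 \cdot \{1, \rho_1 \rho_2, \rho_1 \rho_3, \rho_2 \rho_3\}$, and those at the odd vertices are $X_0 \cdot \{\rho_1, \rho_2, \rho_3, \rho_1 \rho_2 \rho_3\}$, where $X_0, \rho_r \in 1 + 4\OO$ and $\rho_r \neq 1$. Let $p, q$ be the products of $X + V$ over the even and the odd vertices, and let $p^*, q^*$ be the corresponding products of $XV + 1$. Then $p q^* = q p^*$. Expanding gives
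\[ p - q = D V (V^2 - C), \qquad p^* - q^* = D V (1 - C V^2), \]
where $D = X_0 \prod_r (1 - \rho_r) \neq 0$ and $C = X_0^2 \rho_1 \rho_2 \rho_3$. Hence $(V^2 - C) q^* = (1 - C V^2) q$, that is,
\[ (V^2 - C)(q^* / q - 1) = (1 - V^2)(1 + C). \]
The right side has valuation $v(V - 1) + 2$. But $V^2 - C \in 4\OO$, and each factor $1 + (X - 1)(V - 1) / (X + V)$ of $q^* / q$ lies in $1 + 2(V - 1)\OO$. So the left side has valuation at least $v(V - 1) + 3$, a contradiction.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{thm main}(b))]
Suppose that $n \leq 1$ and $N \geq 5$. The branch points are defined over $K_2$. By Proposition \ref{prop no cut} and Remark \ref{rmk tubes}(c), we may change the coordinate over $K_2$ so that $\alpha_1 = 0$, $\alpha_2 = 1$, $\alpha_5 = \infty$, and $\alpha_1, \dots, \alpha_4$ are integral with distinct residues $a_i = r_i^2 \in \ff$. By Proposition \ref{prop cross-ratios}(a), the differences of these four points are squares in $K_\infty$. Since $K_\infty / K_2$ is procyclic, each difference is a square or $\sqrt{-1}$ times a square in $K_2$.

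Let $\varpi = \sqrt{-1} - 1$, so that $\varpi^2 = -2 - 2\varpi$, and write $[a]$ for Teichm\"uller lifts. Squaring $1 + \varpi s$ with $s \in W$ shows that the square of a unit of $K_2$ is congruent modulo $4$ to
\begin{equation} \label{eq squares}
[a] (1 + 2[e] + 2 \varpi [e']), \qquad \text{with } e'^2 = e^2 + e.
\end{equation}
For $i = 3, 4$, write $\alpha_i \equiv [a_i] (1 + \varpi [m_i]) \pmod 2$. The condition on $\alpha_i$ gives $m_i \in \ff_2$, and the condition on $1 - \alpha_i$ gives $m_i a_i / (1 + a_i) \in \ff_2$. Hence $m_i = 0$.

For $1 \leq i \leq 4$ we may therefore write $\alpha_i \equiv [a_i] + 2[\nu_i] + 2 \varpi [\nu_i'] \pmod 4$, and all the differences are squares in $K_2$. As $[a_i] + [a_k] \equiv [a_i + a_k] + 2[r_i r_k] \pmod 4$, the difference $\alpha_i - \alpha_k$ has the form (\ref{eq squares}) with
\[ e = \frac{r_i r_k + a_k + \nu_i + \nu_k}{a_i + a_k}, \qquad e' = \frac{\nu_i' + \nu_k'}{a_i + a_k}. \]
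Setting $\phi_i = \nu_i'^2 + \nu_i^2 + a_i \nu_i$, the relation $e'^2 = e^2 + e$ becomes
\[ r_i^3 r_k + r_i r_k^3 = \phi_i + \phi_k + r_i^2 \nu_k + r_k^2 \nu_i. \]
In $\bigwedge^2 \ff^4$ this says that $r^3 \wedge r = \phi \wedge \mathbf{1} + r^2 \wedge \nu$, where $r^m = (r_i^m)_i$ and $\mathbf{1} = r^0$. Wedging with $\mathbf{1} \wedge r^2$, we find that the Vandermonde determinant of the distinct elements $r_1, \dots, r_4$ vanishes. This contradiction shows that $N \leq 4$.
\end{proof}

\section{Conjugating the theta polynomial} \label{sec conjugating}

From now on we assume that $n \geq 2$, and we fix $\sigma$ with $\chi(\sigma) = 1 + 2^{n-1}$. We will see that $\sigma$ acts on $P$ by multiplying the variables by fourth roots of unity. Since $\sigma$ also preserves the shape of (\ref{eq pairwise}), this imposes relations on the $u_{ik}$.

\subsection{An expansion in trees}

For a set $E$ of indices, let $\mathcal{A}_E$ be the quotient of $\OO[t_1, \dots, t_N]$ by the relations $t_m^2 = -1$ for $m \in E$ and $t_m^2 = 1$ for $m \notin E$. We have $P \in 1 + 2\mathcal{A}_E$, so in this algebra we may write
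\[ 2 \log P = \sum_{S \in M} h_S^E \, t^S, \qquad h_S^E \in 4\OO. \]

\begin{prop} \label{prop conjugate}
There are fourth roots of unity $\omega_m$, with $\omega_m^2 = -1$ exactly when $m \in R$, such that $\omega_i \omega_k h_{\{i, k\}}^R = 4 \sigma(u_{ik})$. Moreover, we have $h_S^R = 0$ whenever $|S| \geq 4$.
\end{prop}

\begin{proof}
Let $c = 2^n \beta$, so that $\chi(\sigma) \beta = \beta + \frac{1}{2} c$. By Proposition \ref{prop Z} we have $\sigma Z_S = \sqrt{-1}^{\, a^t c a} Z_S$. By (\ref{eq form}), the function $S \mapsto a^t c a - |S \cap R|$ is a homomorphism $M \to \zz / 4\zz$. It therefore has the form $2 |S \cap E|$ for some set $E$, and we get $\sigma Z_S = \omega^S Z_S$ with $\omega$ as described. Thus $\sigma(P(s)) = P(\omega_1 s_1, \dots, \omega_N s_N)$ for all $s \in \{\pm 1\}^N$. Now take logarithms and compare coefficients with (\ref{eq pairwise}).
\end{proof}

\begin{dfn}
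An \emph{$E$-tree} $\Gamma$ is a finite tree, with $|\Gamma| \geq 1$ edges, whose vertices are labelled by indices in such a way that adjacent vertices have distinct labels and every vertex other than a leaf has its label in $E$. Its \emph{boundary} $\partial \Gamma$ is the set of indices $i$ such that the degrees of the vertices labelled $i$ have odd sum. We write $u^\Gamma$ for the product of the elements $u_{ik}$ over the edges of $\Gamma$.
\end{dfn}

\begin{prop} \label{prop trees}
For non-empty $S \in M$, there is an expression
\[ h_S^E = \sum_{\partial \Gamma = S} c_\Gamma \, 4^{|\Gamma|} u^\Gamma, \qquad c_\Gamma \in \OO, \]
as a finite sum over isomorphism classes of $E$-trees. We have $c_\Gamma \equiv 1 \pmod 8$ for every such tree with one or two edges. If $|S| = 4$, we have $c_\Gamma \equiv -1 \pmod 8$ for every such tree with three edges (which is necessarily a star).
\end{prop}

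\begin{proof}
For $E = \varnothing$ this is (\ref{eq pairwise}). We pass from $E$ to $E' = E \sqcup \{m\}$. Write $P = P_0 (1 + \xi t_m)$, where $P_0$ and $\xi$ lie in the algebra of the other variables and $\xi$ is divisible by $2$. Write $2 \log P$ as $H + B t_m$ in $\mathcal{A}_E$ and as $H' + B' t_m$ in $\mathcal{A}_{E'}$. Then
\[ B = 2 \operatorname{artanh} \xi, \qquad B' = 2 \arctan \xi = \arctan(\sinh B), \qquad H' - H = \log \frac{1 + \xi^2}{1 - \xi^2} = \log \cosh B. \]
The derivatives of $\arctan \circ \sinh$ and $\log \circ \cosh$ are $1 / \cosh$ and $\tanh$, all of whose derivatives at $0$ are integers. Hence
\[ H' + B' t_m = H + \sum_{r \geq 1} \kappa_r \, t_m^{\, r \bmod 2} \frac{B^r}{r!}, \qquad \kappa_r \in \zz, \quad \kappa_1 = \kappa_2 = 1, \quad \kappa_3 = -1, \]
and the series converges because $B$ is divisible by $4$.

Expand the powers of $B = \sum_{S \ni m} h_S^E t^{S \smallsetminus \{m\}}$ by the multinomial theorem, and group the terms according to which summands of $B$ occur to an odd power. For $h \in 4\OO$ and $l \geq 2$, we have $h^l / l! \in 8 h^{\, l \bmod 2} \OO$. It follows that $h_S^{E'}$ is a sum of terms $\varepsilon \, h_{S_1}^E \cdots h_{S_r}^E$, plus $h_S^E$ if $m \notin S$. There is one term for each collection of distinct sets $S_1, \dots, S_r$ containing $m$ whose symmetric difference is $S$. Here $\varepsilon \in \OO$, and $\varepsilon \equiv \kappa_r \pmod 8$ if the sets $S_i \smallsetminus \{m\}$ are disjoint.

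Now substitute the expansions of the $h_{S_i}^E$. Given $E$-trees with boundaries $S_1, \dots, S_r$, choose a vertex labelled $m$ in each and identify these vertices. The result is an $E'$-tree with boundary $S$, which gives the required expansion. A path with two edges or a star with three edges, centered at $m$, arises in only one way, namely from its single edges, because $m$ labels only leaves of $E$-trees. Its coefficient is thus $\kappa_2$ or $\kappa_3$ modulo $8$. The coefficients of $E$-trees do not change modulo $8$.
\end{proof}

\subsection{Bounding the widths}

The expansion is useful only if a detour through an index in $R$ cannot make a term much larger. By Remark \ref{rmk tubes}(a), this amounts to a bound on widths.

\begin{prop} \label{prop width}
For $j \in R$ we have $\delta_j \leq 2^{2-n}$.
\end{prop}

\begin{proof}
Let $i, k$ be neighbors of $j$ with $d := d_{ik} > 0$, and set $\varrho = u_{ik} / (u_{ij} u_{jk})$, which has valuation $d$. The only common neighbor of $i$ and $k$ is $j$, so Proposition \ref{prop trees} gives
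\[ h_{\{i, k\}}^R \equiv 4 u_{ik} + 16 u_{ij} u_{jk} \pmod{16\mm}, \qquad h_{\{i, j\}}^R \equiv 4 u_{ij}, \quad h_{\{j, k\}}^R \equiv 4 u_{jk} \pmod{16}. \]
As $\omega_j^2 = -1$, Proposition \ref{prop conjugate} yields $\sigma \varrho \equiv -\varrho - 4 \pmod{4\mm}$.

Let $q_i, q_j, q_k$ be binary quadratic forms over $K_n$ cutting out the three twins, and let $\langle \, , \rangle$ be the bilinear form attached to the discriminant. Their Gram determinant $\Delta$ is $-4$ times the square of the determinant of their coefficients, so it is a square in $K_n$. Let $\zeta$ be a primitive $2^n$th root of unity. The splitting field of $q_j$ is $K_{n+1} = K_n(\sqrt{\zeta})$, and so
\[ \psi := \frac{4 \Delta}{\disc(q_j) \langle q_i, q_k \rangle^2} \]
has the form $\zeta w^2$ with $w \in K_n$. After scaling the three forms to have discriminant $1$, their pairings are $G_{ik} = \pm (\lambda_{ik} + 1) / (\lambda_{ik} - 1) \in \pm (8 u_{ik})^{-1} (1 + 8\OO)$, and similarly for the other two pairs. Therefore
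\[ \psi = \frac{4 (1 + 2 G_{ij} G_{jk} G_{ik} - G_{ij}^2 - G_{jk}^2 - G_{ik}^2)}{G_{ik}^2} \equiv \pm \varrho - 4 \pmod{4\mm}. \]
We conclude that $v(\psi) \geq \min\{d, 2\}$ and $v(\sigma \psi + \psi) = 2$.

The field $K_n$ has ring of integers $W[\zeta]$ and uniformizer $\varpi = \zeta - 1$, and $\sigma \zeta = -\zeta$. Checking on units and on $\varpi$, we get $\sigma w / w \in 1 + 2 \varpi^{-1} \OO$. Hence $-\sigma \psi / \psi \in 1 + 4 \varpi^{-2} \OO$, which gives $2 \geq v(\psi) + 2 - 2 v(\varpi)$. Thus $\min\{d, 2\} \leq 2 v(\varpi) = 2^{2-n} \leq 1$, as desired.
\end{proof}

\section{Counting the twins} \label{sec counting}

This section is devoted to the following result. Together with Theorem \ref{thm main}(b), it proves Theorem \ref{thm main}(a).

\begin{thm} \label{thm six}
If $n \geq 2$, then $N \leq 6$.
\end{thm}

We assume throughout that $N \geq 7$. Call an index $m$ \emph{thin} if $\delta_m \leq \frac{1}{2}$. Every element of $R$ is thin, by Proposition \ref{prop no cut} if $n = 2$ and by Proposition \ref{prop width} if $n \geq 3$.

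\subsection{Relations among four twins}

For a set $I$ of four indices and any index $m$, define
\[ \Sigma(I) = \sum_{m \in I \cap R} \ \prod_{i \in I \smallsetminus \{m\}} u_{mi}, \qquad w_m(I) = \sum_{i \in I} d_{mi}, \qquad w(I) = \min_{m \in I \cap R} w_m(I). \]
The summand of $\Sigma(I)$ indexed by $m$ has valuation $w_m(I)$. Since $h_I^R = 0$, Proposition \ref{prop trees} gives
\begin{equation} \label{eq four}
v(\Sigma(I)) \geq \min \Big\{ w(I) + 3, \ \min_\Gamma \big( 2 (|\Gamma| - 3) + v(u^\Gamma) \big) \Big\},
\end{equation}
where $\Gamma$ runs over the $R$-trees with boundary $I$ and at least four edges.

To estimate $v(u^\Gamma)$, give an edge with labels $i, k$ the weight $d_{ik}$. By Remark \ref{rmk tubes}(a), a walk from $i$ to $k$ with $r \geq 1$ edges, all of whose intermediate labels are thin, has weight at least
\begin{equation} \label{eq walk}
d_{ik} - \tfrac{1}{2} (r - 1).
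\end{equation}
This applies in particular to any path in an $R$-tree.

\begin{lemma} \label{lemma one outside}
At most one index lies outside $R$.
\end{lemma}

\begin{proof}
Suppose that there are distinct $j, k, l \notin R$. Choose $i \in R$ minimizing $d_{ij} + d_{ik} + d_{il}$, and let $I = \{i, j, k, l\}$. Then $v(\Sigma(I)) = w(I)$. An $R$-tree with boundary $I$ has leaves labelled $j, k, l$, which are joined by edge-disjoint paths to a vertex with label in $R$. So $v(u^\Gamma) \geq w(I) - \frac{1}{2} (|\Gamma| - 3)$, and (\ref{eq four}) gives $v(\Sigma(I)) > w(I)$, a contradiction.

Suppose next that exactly two indices $j, j'$ lie outside $R$. For $i \in R$ put $b_i = u_{ij} u_{ij'}$, and let $\mu = \min_{i \in R} v(b_i)$. For $I = \{i, k, j, j'\}$ we have $\Sigma(I) = u_{ik} (b_i + b_k)$. From an $R$-tree with boundary $I$, remove a path joining the labels $i$ and $k$. The remaining edges form a multigraph on the set of indices whose vertices of odd degree are $j$ and $j'$, so they contain a simple path from $j$ to $j'$. Its intermediate labels lie in $R$, and there is at least one, since no edge of $\Gamma$ joins two leaves. By (\ref{eq walk}) we get $v(u^\Gamma) \geq d_{ik} + \mu - \frac{1}{2} (|\Gamma| - 3)$.

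Hence $v(b_i + b_k) \geq \mu + \frac{3}{2}$ for all distinct $i, k \in R$. If $v(b_i) = \mu$, this contradicts the identity $2 b_i = (b_i + b_k) + (b_i + b_l) - (b_k + b_l)$.
\end{proof}

\begin{lemma} \label{lemma error}
We always have $v(\Sigma(I)) \geq 2$. If every index outside $I$ is thin, then
\[ v(\Sigma(I)) \geq \min \Big\{ w(I) + \tfrac{3}{2}, \ \min_{m \in R \smallsetminus I} w_m(I) + 2 \Big\}. \]
\end{lemma}

\begin{proof}
The first claim is clear from (\ref{eq four}). For the second, write $I = \{i_1, i_2, i_3, j\}$ with $i_1, i_2, i_3 \in R$, so that all indices other than $j$ are thin. In an $R$-tree with boundary $I$, choose vertices labelled $i_1, i_2, i_3$. Their median has a label $m \in R$ and is joined to them by edge-disjoint paths. If $m \neq j$, the remaining edges have odd degree exactly at the labels $m$ and $j$, so they contain a simple path from $m$ to $j$.

We have found edge-disjoint walks from $m$ to each element of $I \smallsetminus \{m\}$. By (\ref{eq walk}), the valuation $v(u^\Gamma)$ is at least $w_m(I) - \frac{1}{2} (|\Gamma| - 3)$ if $m \in I$, and at least $w_m(I) - \frac{1}{2} (|\Gamma| - 4)$ otherwise. Now apply (\ref{eq four}).
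\end{proof}

\begin{dfn}
A set $I$ of four indices is \emph{balanced} if $v(\Sigma(I)) > w(I) + 1$.
\end{dfn}

\subsection{Relations among five twins}

We next combine the relations coming from several balanced sets. Write $[\ , \ ]$ for the determinant on $\Kb^2$.

\begin{lemma} \label{lemma vectors}
For thin indices $i$, there are vectors $\ell_i \in \Kb^2$ representing the points $\alpha_i \in \pp^1$ such that, with $[ik] := [\ell_i, \ell_k]$, we have $u_{ik} [ik]^2 \in 1 + 2\mm$ for $i \neq k$.
\end{lemma}

\begin{proof}
Consider the path between two branch points outside the twin $i$. If it meets the interior of $U_i$, it enters and leaves $U_i$ at contact points. So its distance from $L_i$ is at least $2 - \frac{1}{2} \delta_i > 1$, and the corresponding cross-ratio lies in $1 + 2\mm$. We can therefore represent $\alpha_i, \alpha_i'$ by vectors $\ell_i, \ell_i'$ such that $[\ell_i', \ell] / [\ell_i, \ell] \in 1 + 2\mm$ whenever $\ell$ represents another branch point. Scaling both vectors by the same factor, we arrange that $[\ell_i, \ell_i'] = 4$. The lemma now follows from
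\[ \frac{[\ell_i, \ell_i'] [\ell_k, \ell_k']}{[\ell_i, \ell_k'] [\ell_i', \ell_k]} = \lambda_{ik} - 1 \in 16 u_{ik} (1 + 8\OO). \qedhere \]
\end{proof}

Let $F$ be a set of five indices. For $i \in F \cap R$, put
\[ B_i = \prod_{k \in F \smallsetminus \{i\}} u_{ik}, \qquad T_i = B_i \, \ell_i \otimes \ell_i. \]
Let $m_1, m_2, m_3 \in F$ be distinct thin indices, and let $\xi$ be the median of $\alpha_{m_1}, \alpha_{m_2}, \alpha_{m_3}$. The point $\xi$ corresponds to a lattice $\Lambda \subset \Kb^2$, and the directions at $\xi$ correspond to the lines in $\Lambda / \mm \Lambda$. Multiply all the $T_i$ by one constant so that they lie in $\Lambda \otimes \Lambda$ and their reductions $\bar{T}_i$ are not all zero. We say that $i$ is \emph{leading} at $\xi$ if $\bar{T}_i \neq 0$. If $m \in F$ is thin and neither $\alpha_i$ nor $\alpha_k$ lies in the direction of $\alpha_m$, then pairing with $\ell_m \otimes \ell_m$ shows that the valuations with respect to $\Lambda$ satisfy
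\begin{equation} \label{eq leading}
v(T_i) - v(T_k) = w_i(F \smallsetminus \{m\}) - w_k(F \smallsetminus \{m\}).
\end{equation}

\begin{prop} \label{prop five}
If the three sets $F \smallsetminus \{m_r\}$ are balanced, then $\sum_{i \in F \cap R} \bar{T}_i = 0$. In particular, if the points $\alpha_i$ with $i \in F \cap R$ occupy at most three directions at $\xi$, then no direction contains exactly one leading index.
\end{prop}

\begin{proof}
Consider the quadratic form $\varphi(\ell) = \sum_i B_i [\ell_i, \ell]^2$. For $m = m_r$, the terms of $\varphi(\ell_m)$ agree with those of $\Sigma(F \smallsetminus \{m\}) = \sum_{i \neq m} B_i / u_{im}$ up to factors in $1 + 2\mm$. So $\varphi(\ell_m)$ lies in $2\mm$ times its largest term.

Scale the determinant to be unimodular on $\Lambda$, and scale the $B_i$ as above. Then each term of $\varphi$ is integral on $\Lambda$, and $\varphi$ takes values in $2\mm$ at three primitive vectors with pairwise independent reductions. By interpolation, its three coefficients in a basis of $\Lambda$ lie in $2\mm$. Up to sign, these coefficients are the two diagonal entries of $\sum T_i$ and twice its off-diagonal entry. Hence $\sum \bar{T}_i = 0$. The last claim holds because the tensor squares of three pairwise independent vectors are linearly independent.
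\end{proof}

\subsection{The possible configurations}

\begin{lemma} \label{lemma no ramified cut}
No element of $R$ is a cut index.
\end{lemma}

\begin{proof}
Let $m \in R$ be a cut index. If it has three or more neighbors, choose three which do not all share a contact point, and let $I$ consist of these and $m$. Then $w_m(I) = 0$ while the other three $w_i(I)$ are positive. So $\Sigma(I)$ is a unit, against Lemma \ref{lemma error}. Thus $m$ has exactly two neighbors $i$ and $j$, at distinct contact points.

Suppose that $j$ is a cut index outside $R$. Take a neighbor $l$ of $j$ with $d := d_{ml} > 0$, and let $I = \{i, m, j, l\}$. We have $w_m(I) = d$, while $w_i(I) = d_{ij} + d_{il}$ and $w_l(I) = d + d_{il}$ both exceed $d$. So $v(\Sigma(I)) = d$. But every $m' \in R \smallsetminus I$ satisfies $w_{m'}(I) \geq d_{m'm} + d_{m'l} \geq d - \frac{1}{2}$, and Lemma \ref{lemma error} gives $v(\Sigma(I)) > d$.

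Each neighbor of $m$ is therefore either a cut index in $R$ or has $m$ as its only neighbor. It follows that the contact graph is a path whose inner vertices are cut indices in $R$. All indices are then thin, and $d_{ik}$ is the sum of the widths of the indices strictly between $i$ and $k$.

Let $F = \{1, \dots, 5\}$ consist of consecutive vertices of this path. The sets $F \smallsetminus \{1\}$ and $F \smallsetminus \{5\}$ have $w \leq \delta_3 \leq \frac{1}{2}$, so they are balanced. For $I = F \smallsetminus \{3\}$ we have
\[ w_3(I) + 2 = \delta_2 + \delta_4 + 2 > 2\delta_3 + \delta_4 + 1 = w_2(I) + 1, \]
and each $m' \notin F$ has $w_{m'}(I) \geq \min\{w_2(I), w_4(I)\}$. So $I$ is balanced too.

The median of $\alpha_1, \alpha_3, \alpha_5$ lies in the interior of $U_3$, and the directions there divide $F$ into $\{1, 2\}$, $\{3\}$, $\{4, 5\}$. The index $1$ is not leading: either $1 \notin R$, or (\ref{eq leading}) with $m = 5$ gives $v(T_1) - v(T_2) = 2\delta_2 > 0$. By symmetry, $5$ is not leading either. Each direction thus contains at most one leading index, which contradicts Proposition \ref{prop five}.
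\end{proof}

\begin{lemma} \label{lemma all ramified}
Every index lies in $R$.
\end{lemma}

\begin{proof}
Suppose that $j \notin R$. By Lemmas \ref{lemma one outside} and \ref{lemma no ramified cut}, every other tube $U_i$ has a single contact point $p_i$, which lies on $U_j$ by connectedness. So $d_{ij} = 0$ and $d_{ik} = \dist(p_i, p_k)$.

We claim that every set $I = \{j, i_1, i_2, i_3\}$ is balanced. Let $o$ be the median of the three points $p_{i_r}$, and let $r_1, r_2, r_3$ be its distances to them, so that $w(I) = \sum r_s + \min r_s$. At most two directions at $o$ fail to lead away from $L_j$, so $\min r_s$ is the distance from $o$ to the boundary of $U_j$. For $m \in R \smallsetminus I$ we thus have $w_m(I) \geq \sum r_s + \dist(o, p_m) \geq w(I)$, and Lemma \ref{lemma error} proves the claim.

We may now apply Proposition \ref{prop five} to $F = \{j, 1, 2, 3, 4\}$, where $1, 2, 3, 4$ stand for any four elements of $R$. Note that $B_i \approx u_{ij} / \prod_k [ik]^2$, where $k$ runs over the other three of them. There are two cases.

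Suppose that the paths from $\alpha_1$ to $\alpha_2$ and from $\alpha_3$ to $\alpha_4$ are disjoint; we call this a \emph{split} $(12|34)$. At the median of $\alpha_1, \alpha_3, \alpha_4$, the leading indices must be exactly $1$ and $2$, with $\bar{T}_1 = \bar{T}_2$. By (\ref{eq leading}) with $m = 4$, this gives
\begin{equation} \label{eq split}
d_{12} < d_{13} = d_{23}.
\end{equation}
Pairing with $\ell_3 \otimes \ell_4$ also gives $B_1 [13][14] \approx B_2 [23][24]$, that is,
\begin{equation} \label{eq ratio}
\frac{u_{1j}}{u_{2j}} \approx \frac{[13][14]}{[23][24]}.
\end{equation}
Suppose instead that the four points lie in distinct directions at some point $\xi$. Up to scaling, the only linear relation among the tensor squares of these directions is the reduction of Lagrange's identity $\sum_i \ell_i \otimes \ell_i / \prod_k [ik] = 0$, whose terms have equal valuations at $\xi$. So the four quantities $B_i \prod_k [ik]$ agree up to $\approx$, and (\ref{eq ratio}) holds again.

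Now take five elements of $R$, and consider the convex hull of $\alpha_1, \dots, \alpha_5$. If it is trivalent, we can number the points so that $(34|12)$ and $(13|45)$ are both splits. By (\ref{eq split}), the first gives $d_{13} = d_{14}$ and the second gives $d_{13} < d_{14}$, which is absurd.

Otherwise, we can number them so that $\alpha_1, \dots, \alpha_4$ lie in distinct directions at some point, and $\alpha_5$ lies in none of the first three directions. Then (\ref{eq ratio}) applies to both $(1, 2, 3, 5)$ and $(1, 2, 4, 5)$, and we obtain $[13][24] \approx [14][23]$. This is impossible, since the difference of these two products is $[12][34]$, which has the same valuation as each of them.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{thm six})]
By the last two lemmas, every index lies in $R$ and there is no cut index. So all tubes pass through one point $\xi$, all $u_{ik}$ are units, and every set of four indices is balanced. As all $[ik]$ are units, the vectors $\ell_i$ span a lattice corresponding to $\xi$. In a suitable basis they reduce to $e_i \cdot (a_i, 1)$, where $e_i \in \ff^\times$ and the elements $a_i = r_i^2 \in \ff$ are distinct.

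Put $c_i = e_i^{-2}$. For any set $F$ of five indices, the tensors $\bar{T}_i$ are, up to a common factor, equal to $c_i^2 (a_i, 1)^{\otimes 2} / \prod_{k \in F \smallsetminus \{i\}} (a_i - a_k)^2$. Taking square roots in Proposition \ref{prop five}, we get
\[ \sum_{i \in F} \frac{c_i r_i^s}{\prod_{k \in F \smallsetminus \{i\}} (a_i - a_k)} = 0 \qquad \text{for } s = 0, 1, 2. \]
These sums are fourth divided differences. Hence there are polynomials $Q_s \in \ff[X]$ of degree at most $3$ with $Q_s(a_i) = c_i r_i^s$ for all $N$ indices $i$.

The polynomial $X Q_0 - Q_2$ has degree at most $4$ and vanishes at every $a_i$, so it is zero, and $\deg Q_0 \leq 2$. The polynomial $X Q_0(X^2) - Q_1(X^2)$ therefore has degree at most $6$. It is nonzero, because its odd part is nonzero. But it vanishes at the $N \geq 7$ distinct points $r_i$. This contradiction completes the proof.
\end{proof}

\section{Examples and special cases} \label{sec examples}

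We finish by applying Theorem \ref{thm main} to some classes of abelian varieties and by indicating its limits.

\begin{ex}
Ekedahl and Serre \cite{ES} asked whether the curves whose Jacobians are isogenous to products of elliptic curves have bounded genus. Let $E_1, \dots, E_g$ be elliptic curves with CM by arbitrary orders in imaginary quadratic fields whose discriminants are $\equiv 1 \pmod 8$; the fields may be equal or distinct. By Corollary \ref{cor split}, if $g \geq 6$ then $E_1 \times \dots \times E_g$ is not isogenous over $\cc$ to a hyperelliptic Jacobian. For instance, this applies to the $g$th power of the curve $y^2 + xy = x^3 - x^2 - 2x - 1$, which has CM by $\qq(\sqrt{-7})$.
\end{ex}

\begin{ex}
Let $E$ be a Weyl CM field of degree $2g \geq 12$, meaning that its Galois closure has group $\{\pm 1\}^g \rtimes S_g$. Suppose that each $2$-adic place of its maximal real subfield splits in $E$; the local degrees and ramification indices over $\qq_2$ may be arbitrary. Choosing one place of $E$ from each conjugate pair defines a CM type all of whose slopes are $0$ or $1$. All CM types of $E$ are Galois conjugate, so every $g$-dimensional abelian variety with CM by $E$ is ordinary at some place above $2$. Hence none of them is a hyperelliptic Jacobian.
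\end{ex}

\begin{ex}
Let $\bar{Y} / \ff$ be a smooth ordinary curve of genus $g$. If $g \geq 6$, no lift of $\bar{Y}$ to characteristic $0$ is hyperelliptic with CM Jacobian. If $g \geq 4$, the canonical lift of its polarized Jacobian is not a hyperelliptic Jacobian. If $g = 2$, on the other hand, the canonical lift is an indecomposable principally polarized abelian surface, and so it is the Jacobian of a curve of genus $2$. This gives infinitely many curves satisfying the hypotheses of Theorem \ref{thm main}.
\end{ex}

\begin{ex}
The Jacobian of $y^2 = x^{2g+1} + 1$ has CM for every $g$, so the hypothesis at $2$ cannot be dropped. This Jacobian is ordinary at each prime $p \equiv 1 \pmod{2g+1}$, so the bound in any analog of Theorem \ref{thm main} for odd primes $p$ would have to grow with $p$.
\end{ex}

\end{document}
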